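\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The minimal distance problem for hyperplanes]{The minimal distance problem for hyperplanes in continuous and arithmetic settings, parabolic grids and Heilbronn's triangle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In their work on Heilbronn's triangle problem, Cohen, Pohoata and Zakharov proved that the unit square holds at most $\delta^{-3/2-o(1)}$ incident point-line pairs if each point is at distance at least $\delta$ from all the other lines. Pohoata showed that this exponent is sharp.

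In this paper we determine the exponent for points and hyperplanes in every dimension $d\ge 2$: the maximum is $\delta^{-\frac{d+1}{2}+o(1)}$. The examples come from the parabolic grid of Valtr, Iosevich and Senger, combined with Pohoata's trace argument. A variant gives lower bounds for flats of every dimension, with exponent $d-\frac1d$ for lines.

We also give a short proof of the planar bound in the stronger form $O(\delta^{-3/2}\log\frac1\delta)$. It follows that any $n$ points in the unit square contain a triangle of area $O(n^{-7/6}(\log n)^{2/3})$.

Finally, we reduce the construction modulo an arbitrary prime $q$ and show that, for fixed $d$, the largest matching vector family in $\F_q^{d+1}$ has size $q^{\frac{d+1}{2}+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

The minimal distance problem of Cohen, Pohoata and Zakharov (\cite{CPZ25}) asks how many points can be placed in the unit square, with one line through each, so that every point is far from the lines of the other points. The question makes sense for flats of any dimension. For $1\le k\le d-1$, let $N_{d,k}(\delta)$ be the largest $N$ for which there are points $p_1,\dots,p_N\in[0,1]^d$ and affine $k$-planes $V_1,\dots,V_N$ with
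\begin{equation}\label{problem}
p_i\in V_i,\qquad \dist(p_i,V_j)\ge\delta\quad\text{for } i\ne j.
\end{equation}
We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on the dimension and on fixed parameters such as $\epsilon$.

In the plane the exponent is known. It is proved in \cite{CPZ25} that $N_{2,1}(\delta)\lesssim\delta^{-3/2-\epsilon}$. After constructions by Logunov and Zakharov (\cite{LZ25}) and by Hunter, Pohoata, Verstra\"ete and Zhang (\cite{HPVZ26}), Pohoata (\cite{P26}) obtained the matching bound $N_{2,1}(\delta)\gtrsim\delta^{-3/2+\epsilon}$.

To our knowledge, the exponent has not been determined for any pair $(d,k)$ with $d\ge3$. For lines, Maldague, Wang and Zakharov (\cite{MWZ25}) proved that $N_{3,1}(\delta)\lesssim\delta^{-3+\gamma}$ for some $\gamma>0$. Stacking planar examples gives the lower bound exponent $d-\frac12$, and \cite{HPVZ26} gives $d-o(1)$ as $d\to\infty$. For hyperplanes, the tangent planes of a sphere and a packing argument give
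$$\delta^{-\frac{d-1}{2}}\lesssim N_{d,d-1}(\delta)\lesssim\delta^{-d}.$$
Over a prime field, the hyperplane problem is that of the largest matching vector family, studied by Dvir, Gopalan and Yekhanin (\cite{DGY11}). There the general lower and upper exponents have been $\frac{d-1}{2}$ and $\frac{d+1}{2}$.

Our starting point is a construction of Iosevich and Senger (\cite{IS10}), which extends a planar example of Valtr (\cite{V05}). They take the roughly $n^{d+1}$ points of
$$(n^{-1}\Z)^{d-1}\times n^{-2}\Z$$
in the unit cube, together with the translates of a paraboloid by these points. The equation of each paraboloid takes values in $n^{-2}\Z$ on the grid. This produces many incidences, and by thickening the grid they show that Falconer's estimate (\cite{Fal85}) can fail for a curved norm in every dimension below $\frac{d+1}{2}$.

We use a second consequence of the same integrality. A grid point that misses the tangent hyperplane to one of these paraboloids at a grid point must miss it by $\gtrsim n^{-2}$. With $\delta=n^{-2}$, the grid has about $\delta^{-\frac{d+1}{2}}$ points. We show that the unwanted exact incidences can be removed at almost no cost, and that no other configuration has a larger exponent.

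\begin{theorem}\label{main}
Let $d\ge2$ and $\epsilon>0$. Then for $0<\delta<1$,
$$\delta^{-\frac{d+1}{2}+\epsilon}\lesssim N_{d,d-1}(\delta)\lesssim\delta^{-\frac{d+1}{2}-\epsilon}.$$
\end{theorem}

The lower bound is the case $k=d-1$ of the following result.

\begin{theorem}\label{flats}
Let $1\le k\le d-1$, $\epsilon>0$ and $s_{d,k}=d-\frac{k}{d-k+1}$. Then for $0<\delta<1$,
$$N_{d,k}(\delta)\gtrsim\delta^{-s_{d,k}+\epsilon}.$$
\end{theorem}

\begin{remark}
For lines the exponent is $d-\frac1d$. In $\R^3$ this is $\frac83$, compared with $\frac52$ from stacking. We do not prove a matching upper bound when $k<d-1$.
\end{remark}

\begin{remark}
Several ideas below come from the planar theory. The use of level sets of a quadratic polynomial to obtain configurations of the form (\ref{problem}) is from \cite{HPVZ26}. Removing incidences through the positivity of the trace form of a totally real field, and reducing the result modulo a prime, are due to Pohoata (\cite{P26}). The upper bound in Theorem \ref{main} follows the scheme of \cite{CPZ25}: anisotropic boxes in phase space, a branching function, and a scale at which the set of slopes is stable. We carry this scheme out for hyperplanes, with complete proofs. The argument of Section \ref{heilbronn} is independent of it.
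\end{remark}

\subsection{Structure of the paper}
Section \ref{proof} contains the proofs of Theorems \ref{main} and \ref{flats}. The grid is built in Subsection \ref{grid} and placed in the unit cube in Subsection \ref{assembly}. The upper bound occupies Subsections \ref{falconer} to \ref{finish}. In Section \ref{heilbronn} we replace the factor $\delta^{-\epsilon}$ in the planar upper bound by one logarithm, which sharpens the bound of \cite{CPZ25} for Heilbronn's problem. In Section \ref{fields} we pass to prime fields and determine the exponent for matching vector families. Section \ref{remarks} lists some open problems.

\section{Proof of the main result}\label{proof}

\subsection{Arithmetic underpinnings}\label{grid}

Let $g_1,\dots,g_r>1$ be pairwise coprime squarefree integers. Put $\kappa=2^r$ and
$$\Oo=\Z[\sqrt{g_1},\dots,\sqrt{g_r}]\subset\R.$$
For $S\subset\{1,\dots,r\}$ let $g_S=\prod_{i\in S}g_i$. The $\kappa$ numbers $\sqrt{g_S}$ form a $\Z$-basis of $\Oo$. For $z=\sum_S z_S\sqrt{g_S}$ set
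$$\|z\|=\max_S|z_S|,\qquad \lambda(z)=z_\emptyset.$$
Thus $\kappa\lambda$ is the trace. We have $\|zz'\|\lesssim\|z\|\|z'\|$, and
\begin{equation}\label{positive}
\lambda(z^2)=\sum_S g_Sz_S^2>0\qquad\text{for } z\ne0.
\end{equation}
Let $\sigma=\sum_S\sqrt{g_S}$. The $\kappa$ conjugates of $z$ are obtained by changing the signs of the square roots. They lie in $\Oo$ and have absolute value at most $\sigma\|z\|$. Their product $\operatorname{Nm}(z)$ is a nonzero integer when $z\neq0$, so
\begin{equation}\label{liouville}
|\operatorname{Nm}(z)|\le(\sigma\|z\|)^{\kappa},\qquad |z|\ge(\sigma\|z\|)^{1-\kappa}\qquad\text{for } z\ne0.
\end{equation}

For a positive integer $T$, let $\Oo(T)$ be the set of the $T^\kappa$ elements with $0\le z_S<T$ for all $S$. Write $m=d-k$ and define
$$G_n=\Oo(n^m)^k\times\Oo(n^{m+1})^m,\qquad \#G_n=n^{\kappa m(d+1)}.$$
When $m=1$ and $\Oo$ is replaced by $\Z$, this is the grid of \cite{IS10} before scaling.

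Let $p=(x,y)\in G_n$. Expanding each coefficient of $x$ in base $n$, we write
$$x=\sum_{j=1}^m n^{j-1}u_j,\qquad u_j\in\Oo(n)^k.$$
We attach to $p$ the affine functions
$$e_{p,j}(x',y')=y'_j-y_j-2u_j\cdot(x'-x),\qquad 1\le j\le m.$$
Their common zero set is a $k$-plane through $p$. The digit expansion keeps its slopes small, and for $p'\in G_n$ we have
\begin{equation}\label{small}
e_{p,j}(p')\in\Oo,\qquad \|e_{p,j}(p')\|\lesssim n^{m+1}.
\end{equation}

\begin{lemma}\label{subset}
There is a set $P\subset G_n$ with $\#P\gtrsim n^{\kappa m(d+1)-2m}$ such that, for any distinct $p,p'\in P$, some $e_{p,j}(p')$ is nonzero.
\end{lemma}

\begin{proof}
Consider
$$Q(x,y)=x\cdot x-\sum_{j=1}^m n^{j-1}y_j.$$
On $G_n$ the integer $\lambda(Q)$ is $O(n^{2m})$. Let $P$ be its largest level set, which has the required size.

Take $p=(x,y)$ and $p'=(x',y')$ in $P$, and put $z=x'-x$. Then
$$Q(p')-Q(p)=z\cdot z-\sum_{j=1}^m n^{j-1}e_{p,j}(p').$$
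If every $e_{p,j}(p')$ vanishes, then $\lambda(z\cdot z)=0$. By (\ref{positive}) we get $z=0$, and then $y'=y$.
\end{proof}

\subsection{Using the grid to construct separated configurations}\label{assembly}

We now prove Theorem \ref{flats}. Apply the linear map
$$(x,y)\mapsto\left(\frac{x}{\sigma n^m},\frac{y}{\sigma n^{m+1}}\right)$$
to the set $P$ and to its $k$-planes. The points land in $[0,1]^d$. In the new coordinates, $e_{p,j}/(\sigma n^{m+1})$ is an affine function with gradient of length $O(1)$, and it vanishes on the $k$-plane of $p$.

Let $p'\in P$ be different from $p$. By Lemma \ref{subset}, (\ref{small}) and (\ref{liouville}), one of these functions has absolute value
$$\gtrsim n^{(m+1)(1-\kappa)}\,n^{-(m+1)}=n^{-(m+1)\kappa}$$
at $p'$. So (\ref{problem}) holds whenever $\delta\le cn^{-(m+1)\kappa}$, for a constant $c>0$.

For small $\delta$, take the largest such $n$. Since $\frac{m(d+1)}{m+1}=s_{d,k}$, we obtain
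$$N_{d,k}(\delta)\ge\#P\gtrsim\delta^{-s_{d,k}+2/\kappa}.$$
Choosing $r$ so that $2/\kappa\le\epsilon$ proves Theorem \ref{flats}, and with it the lower bound in Theorem \ref{main}.

\subsection{An estimate of Falconer type for matchings}\label{falconer}

A \emph{flag} is a triple $\omega=(x,\xi,t)\in\R^{d-1}\times\R^{d-1}\times\R$. It represents the point $(x,t)$ together with the hyperplane of slope $\xi$ through that point. The height of the point of $\omega$ above the hyperplane of $\omega'$ is
$$A(\omega,\omega')=t-t'-\xi'\cdot(x-x').$$

\begin{definition}
A set of flags is a \emph{$\delta$-matching} if $|A(\omega,\omega')|\ge\delta$ for all distinct $\omega,\omega'$ in the set. We let $M(\delta)$ be the largest size of a $\delta$-matching in $\Omega=[0,1)^{2d-1}$.
\end{definition}

The points of such a matching are $\gtrsim\delta$ apart, so $M(\delta)\lesssim\delta^{-d}$ for $\delta\le1$. For $a,b>0$, the map
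\begin{equation}\label{rescale}
\Psi(x,\xi,t)=\left(\frac{x-x_0}{a},\frac{\xi-\xi_0}{b},\frac{t-\xi_0\cdot x-t_0}{ab}\right)
\end{equation}
satisfies $A(\Psi\omega,\Psi\omega')=A(\omega,\omega')/(ab)$.

Suppose that (\ref{problem}) holds with $k=d-1$. After permuting the coordinates, at least $N/d$ of the hyperplanes are graphs with slope in $[-1,1]^{d-1}$, and their flags form a $\delta$-matching. Applying (\ref{rescale}) with $a=d$, $b=3$, $x_0=0$, $t_0=0$ and $\xi_0=(-1,\dots,-1)$, we find that
\begin{equation}\label{reduction}
N_{d,d-1}(\delta)\le d\,M(\delta/3d).
\end{equation}
It therefore suffices to bound $M(\delta)$.

For a finite set $Y\subset\Omega$, let $\mu$ be the uniform probability measure on $Y$. Let $\mu_1$ and $\mu_2$ be its images under
$$\omega\mapsto(x,t)\qquad\text{and}\qquad\omega\mapsto(\xi,c),\quad c=t-\xi\cdot x.$$
They describe the points and the hyperplanes, respectively, and
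\begin{equation}\label{bilinear}
A(\omega,\omega')=t-\xi'\cdot x-c'.
\end{equation}
Let $m_i(r)$ be the largest $\mu_i$-mass of a cube of side $r$ in $\R^d$. The next lemma combines Falconer's argument with the comparison of scales used by Roth (\cite{R72}), by Guth, Solomon and Wang (\cite{GSW19}), and in \cite{CPZ25}.

\begin{lemma}\label{highlow}
Let $0<\gamma\le1$, $0<\delta\le1$, and let $Y\subset\Omega$ be a nonempty $\delta$-matching. Suppose that
$$\sqrt{m_1(r)m_2(r)}\le\Lambda r^{\frac{d+1}{2}+\gamma}\qquad\text{for } \delta\le r\le1.$$
Then for every $w\ge\delta$,
$$\mu\times\mu\{(\omega,\omega'):|A(\omega,\omega')|\le w\}\lesssim\Lambda w^{1+\gamma},$$
with a constant depending only on $d$ and $\gamma$.
\end{lemma}

\begin{proof}
Write $e(s)=e^{2\pi is}$ and $S(\tau)=\iint e(\tau A)\,d\mu\,d\mu$. We first show that for $R\ge1$,
\begin{equation}\label{dyadic}
\int_{R\le|\tau|\le2R}|S(\tau)|\,d\tau\lesssim R^{\frac{d+1}{2}}\sqrt{m_1(1/R)\,m_2(1/R)}.
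\end{equation}
Take $\chi\in C_c^\infty(\R^{d-1})$ equal to $1$ on $[0,1]^{d-1}$, and put $h_\tau(\xi)=\chi(\xi)\widehat{\mu_1}(\tau\xi,-\tau)$. By (\ref{bilinear}) and Fourier inversion,
$$S(\tau)=\int h_\tau(\xi)e(-\tau c)\,d\mu_2(\xi,c)=\int\widehat{h_\tau}(y)\,\widehat{\mu_2}(-y,\tau)\,dy.$$
The function $\widehat{h_\tau}(y)=\int\widehat\chi(y+\tau x)e(\tau t)\,d\mu_1(x,t)$ decays rapidly for $|y|\ge4\sqrt d\,R$. That range of $y$ contributes $O(R^{-d})$ to (\ref{dyadic}), which is acceptable because $m_i(1/R)\gtrsim R^{-d}$.

By Cauchy--Schwarz, Plancherel and the substitution $\xi\mapsto\tau\xi$, the remaining part is
$$\lesssim R^{-\frac{d-1}{2}}\left(\int_{|\zeta|\le CR}|\widehat{\mu_1}(\zeta)|^2d\zeta\right)^{1/2}\left(\int_{|\zeta|\le CR}|\widehat{\mu_2}(\zeta)|^2d\zeta\right)^{1/2}.$$
Mollifying $\mu_i$ at scale comparable to $1/R$ and using Plancherel shows that the integral of $|\widehat{\mu_i}|^2$ is $\lesssim R^dm_i(1/R)$. This proves (\ref{dyadic}).

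Now let $\phi\ge0$ be smooth, even, supported in $(-1,1)$ and positive on $[-\frac12,\frac12]$, with $\int\phi=1$. Set
$$B(w)=\frac1w\iint\phi(A/w)\,d\mu\,d\mu=\int\widehat\phi(w\tau)S(\tau)\,d\tau.$$
The quantity to be estimated is $\lesssim wB(2w)$. The hypothesis at $r=1$ gives $\Lambda\gtrsim1$, so it is enough to prove that $B(w)\lesssim\Lambda w^\gamma$ for $\delta\le w\le2$.

Only the diagonal contributes to $B(\delta)$. Since $m_i(\delta)\ge1/\#Y$, we get
$$B(\delta)=\frac{\phi(0)}{\delta\,\#Y}\lesssim\Lambda\delta^\gamma.$$
The difference $\widehat\phi(w\tau)-\widehat\phi(\delta\tau)$ is $O(\min\{w^2\tau^2,1\})$, and it is also $O(|\delta\tau|^{-d})$. We sum (\ref{dyadic}) over dyadic $R$, using $m_i(1/R)\le m_i(\delta)$ when $R>1/\delta$. This gives
$$|B(w)-B(\delta)|\lesssim w^2+\sum_{1\le R\le1/\delta}\min\{w^2R^2,1\}\Lambda R^{-\gamma}+\sum_{R>1/\delta}(\delta R)^{\frac{d+1}{2}-d}\Lambda\delta^\gamma\lesssim\Lambda w^\gamma.\qedhere$$
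\end{proof}

\subsection{The branching function of an extremal matching}\label{branching}

Let
$$\theta=\limsup_{\delta\to0}\frac{\log M(\delta)}{\log(1/\delta)}\le d.$$
We must show that $\theta\le\frac{d+1}{2}$. Suppose instead that
$$2\theta\ge d+1+2\eta\qquad\text{for some }\eta\in(0,1].$$
Fix integers $T$ and $I$, in this order, such that
\begin{equation}\label{constants}
T>\frac{8d}{\eta},\qquad I^2>\left(\frac{4dI}{\eta}+1\right)\frac{4dT}{\eta}.
\end{equation}
Then fix an integer $J$ that is sufficiently large in terms of $d,\eta,T,I$. We let $\delta\to0$ along a sequence with $M(\delta)=\delta^{-\theta+o(1)}$, and put $\rho=\delta^{1/J}$.

\subsubsection{Partitions of the space of flags}
For $a,b,h>0$ with $h\ge ab$, consider the partition into the cells
\begin{equation}\label{cells}
x\in x_0+[0,a)^{d-1},\qquad\xi\in\xi_0+[0,b)^{d-1},\qquad t-\xi_0\cdot x\in t_0+[0,h),
\end{equation}
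where $x_0\in a\Z^{d-1}$, $\xi_0\in b\Z^{d-1}$ and $t_0\in h\Z$. When $h=ab$ we call the cells \emph{$(a,b)$-boxes}. Each box is mapped onto $\Omega$ by (\ref{rescale}).

Call two flags \emph{$(a,b,h)$-close} if
$$|x-x'|\lesssim a,\qquad|\xi-\xi'|\lesssim b,\qquad|A(\omega,\omega')|\lesssim h.$$
Up to the implicit constants this relation is symmetric and transitive, because
$$A(\omega,\omega'')=A(\omega,\omega')+A(\omega',\omega'')+(\xi'-\xi'')\cdot(x-x').$$
A partition has \emph{type} $(a,b,h)$ if flags in one cell are $(a,b,h)$-close, and the flags that are $(a,b,h)$-close to any given flag meet $O(1)$ cells. The partition (\ref{cells}) has this type. For two partitions of the same type, the numbers of cells meeting a given set are comparable.

Given $0<w\le1$, we refine the partition into $(a,b)$-boxes in four ways. Rescale each box to $\Omega$, and group its flags according to the cube of the standard $w$-grid that contains the following data.
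$$\begin{array}{lll}
\text{name}&\text{data}&\text{type}\\ \hline
\text{point cells}&(x,t)&(aw,\,b,\,abw)\\
\text{hyperplane cells}&(\xi,c)&(a,\,bw,\,abw)\\
\text{flag cells}&(x,t,\xi,c)&(aw,\,bw,\,abw)\\
\text{slope cells}&\xi&(a,\,bw,\,ab)
\end{array}$$
To verify the types, note that in each case the flags close to a given flag lie in $O(1)$ boxes. In each rescaled box the coordinates are bounded, and
$$A(\omega,\omega')=(t-t')-\xi'\cdot(x-x')=(c-c')+(\xi-\xi')\cdot x.$$
Thus, if $|x-x'|\lesssim w$, the conditions $|A|\lesssim w$ and $|t-t'|\lesssim w$ are equivalent. If $|\xi-\xi'|\lesssim w$, the conditions $|A|\lesssim w$ and $|c-c'|\lesssim w$ are equivalent. The types follow.

\subsubsection{Passing to a uniform subset}
Take the box partitions and their four refinements for $a=\rho^i$, $b=\rho^j$, $w=\rho^l$, with integers $0\le i,j,l\le J$. The number $K$ of these partitions does not depend on $\delta$. Let $X_0\subset\Omega$ be a $\delta$-matching of size $M(\delta)$, and put $L=(1+\log_2\#X_0)^K$.

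By pigeonholing, there are numbers $M_1,\dots,M_K$ and a subset of $X_0$ of size at least $\#X_0/L$ with the following property. Every cell of the $s$-th partition that meets the subset contains between $M_s$ and $2M_s$ flags of $X_0$. There are at most $\#X_0/M_s$ such cells.

As long as some cell of some partition, say the $s$-th, contains a positive number of remaining flags smaller than $M_s/(2KL)$, delete those flags from the subset. At most $\#X_0/(2L)$ flags are deleted in total. We are left with a $\delta$-matching $X$ such that $\#X=\rho^{-\theta J+o(1)}$. In each of the $K$ partitions, the nonempty cells of $X$ have the same size up to a factor $4KL=\rho^{-o(1)}$.

After passing to a subsequence, we may assume that $X$ meets $\rho^{-f(i,j,h)+o(1)}$ cells of type $(\rho^i,\rho^j,\rho^h)$, for all integers $0\le i,j\le2J$ and $0\le h\le i+j$. By (\ref{cells}), the function $f$ is nondecreasing in each variable. Increasing $i$, $j$ or $h$ by one increases $f$ by at most $d-1$, $d-1$ or $1$, respectively. Put
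$$F(i,j)=f(i,j,i+j),\qquad D(i,j)=f(i,j+T,i+j)-F(i,j).$$
Then $F(0,0)=0$, and $F$ increases by at most $d$ when $i$ or $j$ increases by one.

If $i+j\le J$, rescaling shows that a $(\rho^i,\rho^j)$-box contains at most $M(\rho^{J-i-j})\le\rho^{-\theta(J-i-j)-o(1)}$ flags of $X$. Hence
\begin{equation}\label{growth}
\theta(i+j)\le F(i,j)\le d(i+j)\qquad\text{for } i+j\le J.
\end{equation}
By uniformity, the slopes of the flags of $X$ in any nonempty $(\rho^i,\rho^j)$-box occupy $\rho^{-D(i,j)+o(1)}$ cubes of side $\rho^{j+T}$. A $(\rho^{i+1},\rho^j)$-box meets $O(1)$ of the $(\rho^i,\rho^j)$-boxes. Therefore
\begin{equation}\label{monotone}
0\le D(i+1,j)\le D(i,j)\le dT\qquad\text{for } i<J,\ j\le J-T.
\end{equation}

\begin{lemma}\label{choice}
There are integers $i,j\ge0$, with $i+j\le I+8dI/\eta$, such that
\begin{align}
F(i+l,j+l)-F(i,j)&\ge(d+1+\eta)l\quad\text{whenever } l\ge0,\ i+j+2l\le J,\label{diagonal}\\
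D(i+T,j)-D(i,j)&\ge-\eta T/4.\label{stable}
\end{align}
\end{lemma}

\begin{proof}
For an integer $0\le u<I$, consider
$$g(j)=F(u+j,j)-(d+1+\eta)j,\qquad 0\le j\le(J-u)/2.$$
By (\ref{growth}), we have $g(j)\ge\eta j$ and $g(0)\le dI$. Also $g(j+1)\le g(j)+2d$.

For an integer $v$ with $I\le v<2I$, let $j$ be the largest index with $g(j)\le2dv$. Then $j\le4dI/\eta$, and the pair $(u+j,j)$ satisfies (\ref{diagonal}). Since $J$ is large, $g(j+1)$ is defined, and so
$$2d(v-1)<g(j)\le2dv.$$
Different values of $v$ therefore give different indices $j$. Varying $u$ and $v$, we obtain $I^2$ distinct pairs that satisfy (\ref{diagonal}) and have $j\le4dI/\eta$.

For fixed $j$, (\ref{monotone}) shows that the numbers $D(i,j)-D(i+T,j)$, $0\le i\le J-T$, are nonnegative and have sum at most $dT^2$. So (\ref{stable}) fails for at most $4dT/\eta$ values of $i$. By (\ref{constants}), one of our $I^2$ pairs satisfies (\ref{stable}).
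\end{proof}

\subsection{Counting incidences in the chosen box}\label{finish}

Take $(i,j)$ from Lemma \ref{choice} and put $J'=J-i-j$. Choose a $(\rho^i,\rho^j)$-box that meets $X$, and rescale it to $\Omega$. The flags of $X$ in this box become a $\rho^{J'}$-matching $Y$. For $0\le l\le J'$ set
\begin{gather*}
P_l=F(i+l,j)-F(i,j),\qquad H_l=F(i,j+l)-F(i,j),\\
\Phi_l=f(i+l,j+l,i+j+l)-F(i,j).
\end{gather*}
By uniformity, at scale $w=\rho^l$ each nonempty point cell of $Y$ has $\mu$-mass $\rho^{P_l+o(1)}$, and each nonempty hyperplane cell has mass $\rho^{H_l+o(1)}$. There are $\rho^{-\Phi_l+o(1)}$ nonempty flag cells.

Suppose that $\omega$ is in the point cell of some $\omega_0\in Y$, and that $\omega'$ is in the hyperplane cell of $\omega_0$. Then $|A(\omega,\omega')|\le C\rho^l$, by (\ref{bilinear}) and the identity $A(\omega_0,\omega_0)=0$. Different flag cells give disjoint sets of such pairs $(\omega,\omega')$. Hence
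\begin{equation}\label{lower}
\mu\times\mu\{|A|\le C\rho^l\}\ge\rho^{P_l+H_l-\Phi_l+o(1)}.
\end{equation}

For an estimate in the other direction, let
$$E=\max_{0\le l\le J'}\big((d+1+\eta)l-P_l-H_l\big).$$
If $\rho^{l+1}<r\le\rho^l$ with $0\le l\le J'$, then
$$\sqrt{m_1(r)m_2(r)}\le\rho^{\frac{(d+1+\eta)l-E}{2}-o(1)}\le\rho^{-\frac E2-d-o(1)}\,r^{\frac{d+1+\eta}{2}}.$$
So Lemma \ref{highlow} applies with $\gamma=\eta/2$ and $\Lambda=\rho^{-E/2-d-o(1)}$. Comparing its conclusion with (\ref{lower}) and letting $\rho\to0$, we obtain
\begin{equation}\label{key}
l+\Phi_l-P_l-H_l\le\frac E2+d-\frac{\eta l}{2}\qquad\text{for } 0\le l\le J'.
\end{equation}

We claim that $E\le2d$. Let $l$ attain the maximum that defines $E$. If $2l\le J'$, then (\ref{diagonal}) gives
$$l+\Phi_l\ge F(i+l,j+l)-F(i,j)\ge(d+1+\eta)l.$$
The left side of (\ref{key}) is then at least $E$, and the claim follows. If $2l>J'$, then (\ref{growth}) gives $P_l,H_l\ge\theta l-d(i+j)$. In this case
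$$E\le2d(i+j)-\eta l\le0,$$
because $i+j$ is bounded independently of $J$, and $J$ is large.

Finally, take $l=T$ in (\ref{key}). From the definitions and the bounds on the increments of $f$,
$$\Phi_T-P_T=D(i+T,j),\qquad H_T\le D(i,j)+T.$$
Together with (\ref{stable}), this yields
$$-\frac{\eta T}{4}\le T+\Phi_T-P_T-H_T\le2d-\frac{\eta T}{2}.$$
This contradicts $T>8d/\eta$. Hence $\theta\le\frac{d+1}{2}$, and (\ref{reduction}) gives the upper bound in Theorem \ref{main}.

\section{Connections with Heilbronn's triangle problem}\label{heilbronn}

In the plane, Subsections \ref{branching} and \ref{finish} and Lemma \ref{highlow} can be replaced by a single positive definite kernel, which gives a better bound. The principle is that of Delsarte (\cite{D73}): if such a kernel is nonpositive on the distinct pairs of a configuration, then its diagonal terms bound the size of the configuration.

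\begin{theorem}\label{plane}
For $0<\delta\le\frac12$ we have $N_{2,1}(\delta)\lesssim\delta^{-3/2}\log(1/\delta)$.
\end{theorem}

The kernel is built from the operator
$$\mathcal Lg(s)=\int_{\R}\frac{g(s)-g(s+u)}{|u|^{3/2}}\,du,$$
whose Fourier multiplier is a positive multiple of $|\tau|^{1/2}$.

\begin{lemma}\label{sign}
Let $a\ne b$ be real numbers, and let $G(s)=|s-a|^{-1/2}|s-b|^{-1/2}$. Then $\mathcal LG(s)\le0$ for all $s\notin\{a,b\}$.
\end{lemma}

\begin{proof}
By translation we may take $s=0$. Put $g=G/G(0)$. On the upper half-plane, with principal branches, define
$$W(z)=z^{-3/2}\left((1-z/a)^{-1/2}(1-z/b)^{-1/2}-1\right).$$
This function is holomorphic, has singularities of order at most $\frac12$ at $0$, $a$ and $b$, and is $O(|z|^{-3/2})$ at infinity. Cauchy's theorem gives $\int_\R W(u+i0)\,du=0$. On the real axis,
$$W(u+i0)=|u|^{-3/2}\big(\alpha(u)g(u)-\beta(u)\big),$$
where $\alpha(u)\in\{\pm1,\pm i\}$ and $\beta(u)\in\{1,i\}$. It follows that
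$$\operatorname{Re}W(u+i0)+\operatorname{Im}W(u+i0)\le|u|^{-3/2}(g(u)-1).$$
Integrating in $u$, we get $0\le-\mathcal Lg(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
By (\ref{reduction}), it suffices to bound the size $N$ of a $\delta$-matching $X\subset[0,1)^3$. Spread a unit mass uniformly over each cube $\omega+[0,\delta/20]^3$, $\omega\in X$, and let $\mu$ be the average of these $N$ measures. Flags from different cubes satisfy $|A|\ge\delta/2$.

Let $\phi\ge0$ be smooth, even and supported in $(-\frac14,\frac14)$, with $\int\phi=1$ and $\widehat\phi\ge0$. Put $\phi_\delta(s)=\delta^{-1}\phi(s/\delta)$ and $h=\mathcal L\phi_\delta$. Then
$$\widehat h\ge0,\qquad \widehat h(\tau)\gtrsim|\tau|^{1/2}\ \text{ for }|\tau|\le1,\qquad |h(s)|\lesssim(\delta+|s|)^{-3/2}.$$
The line of the flag $\omega=(x,\xi,t)$ is the graph of $\ell_\omega(y)=t+\xi(y-x)$. For $x\ne x'$ and $\xi\ne\xi'$, define
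$$K(\omega,\omega')=\int_\R\frac{h(\ell_\omega(y)-\ell_{\omega'}(y))}{|y-x|^{1/2}\,|y-x'|^{1/2}}\,dy.$$
Split this integral at $|y|=C/|\xi-\xi'|$. On the support of $\mu\times\mu$, the integral of the absolute value of the integrand is
\begin{equation}\label{logbound}
\lesssim\delta^{-3/2}\big(1+\big|\log|x-x'|\big|+\big|\log|\xi-\xi'|\big|\big).
\end{equation}
This bound is integrable with respect to $\mu\times\mu$. By Fubini's theorem,
\begin{equation}\label{energy}
\iint K\,d\mu\,d\mu=\int_\R\int_\R\widehat h(\tau)\left|\int\frac{e(\tau\ell_\omega(y))}{|y-x|^{1/2}}\,d\mu(\omega)\right|^2d\tau\,dy\gtrsim1.
\end{equation}
For the last inequality, keep only $2\le y\le3$ and $|\tau|\le\frac1{100}$, where the inner integral has real part $\gtrsim1$.

Now let $\omega$ and $\omega'$ come from different cubes. Substitute $s=\ell_\omega(y)-\ell_{\omega'}(y)$ in the definition of $K$. The points $y=x$ and $y=x'$ correspond to
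$$a=A(\omega,\omega'),\qquad b=-A(\omega',\omega).$$
Here $a-b=(\xi-\xi')(x-x')\ne0$, and neither $a$ nor $b$ lies in the support of $\phi_\delta$. The powers of $|\xi-\xi'|$ cancel in the substitution. With $G$ as in Lemma \ref{sign}, we obtain
$$K(\omega,\omega')=\int(\mathcal L\phi_\delta)\,G\,ds=\int\phi_\delta\,\mathcal LG\,ds\le0.$$
The second equality follows by truncating $\mathcal L$ to $|u|>\epsilon$ and letting $\epsilon\to0$, since $G$ is smooth near the support of $\phi_\delta$.

Thus only pairs from the same cube can contribute positively to (\ref{energy}). By (\ref{logbound}), each cube contributes $O(N^{-2}\delta^{-3/2}\log(1/\delta))$. Summing over the $N$ cubes gives $1\lesssim N^{-1}\delta^{-3/2}\log(1/\delta)$.
\end{proof}

The best upper bound for Heilbronn's problem that we know of is $n^{-7/6+o(1)}$, from \cite{CPZ25}. The reduction used there now gives the following refinement, with the same exponent.

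\begin{corollary}
Any $n\ge3$ points in the unit square contain three that span a triangle of area $O(n^{-7/6}(\log n)^{2/3})$.
\end{corollary}

\begin{proof}
We may assume that $n$ is large. Any $n/2$ of the points contain two at distance $O(n^{-1/2})$. So we can select at least $n/4$ disjoint pairs $\{p_i,p_i'\}$ with $|p_i-p_i'|\lesssim n^{-1/2}$. Let $V_i$ be the line through the $i$-th pair.

By Theorem \ref{plane}, there are $i\ne j$ with $\dist(p_i,V_j)\lesssim(\log n/n)^{2/3}$. The triangle $p_ip_jp_j'$ has the required area.
\end{proof}

\section{An analog of the main result in vector spaces over prime fields}\label{fields}

Let $q$ be a prime. Let $N_{d,k}(\F_q)$ be the largest $N$ for which there are points $p_i$ and affine $k$-planes $V_i$ in $\F_q^d$, $1\le i\le N$, such that $p_i\in V_j$ exactly when $i=j$.

\begin{theorem}\label{primes}
Let $1\le k\le d-1$ and $\epsilon>0$. For every prime $q$,
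$$N_{d,k}(\F_q)\gtrsim q^{s_{d,k}-\epsilon}.$$
\end{theorem}

For $d=2$ and a set of primes of positive density, this is a theorem of Pohoata (\cite{P26}). To reach every prime, we let the ring $\Oo$ depend on $q$, within a finite list.

\begin{proof}
Choose $r$ with $2/\kappa\le\epsilon$, and let $\pi_1,\dots,\pi_{2r}$ be the first $2r$ primes. We may assume that $q$ is large. At least one of
$$\pi_{2i-1},\qquad\pi_{2i},\qquad\pi_{2i-1}\pi_{2i}$$
is a square modulo $q$. Call it $g_i$. There are at most $3^r$ possible rings $\Oo$, so the constants in Subsection \ref{grid} can be taken independent of $q$.

Sending each $\sqrt{g_i}$ to a square root of $g_i$ in $\F_q$ defines a ring homomorphism $\varphi:\Oo\to\F_q$. If $\varphi(z)=0$, then $q$ divides $\operatorname{Nm}(z)$, since $\operatorname{Nm}(z)\in z\Oo$.

Let $n$ be the largest integer with $n^{(m+1)\kappa}\le cq$, where $c>0$ is a small constant. By (\ref{liouville}) and (\ref{small}), $\varphi$ does not annihilate any nonzero $e_{p,j}(p')$ with $p,p'\in G_n$. Apply $\varphi$ to the points of the set $P$ from Lemma \ref{subset} and to the coefficients of the functions $e_{p,j}$. This gives
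$$\#P\gtrsim q^{s_{d,k}-2/\kappa}$$
points and $k$-planes with the required incidences.
\end{proof}

\subsection{Sharpness of the upper bound for matching vector families}

A \emph{matching vector family} of size $N$ in $\F_q^{d+1}$ consists of vectors $u_1,\dots,u_N$ and $v_1,\dots,v_N$ such that $u_i\cdot v_j=0$ exactly when $i=j$. Let $MV(q,d+1)$ be the largest possible size. The known bounds for general fixed $d$ are
$$q^{\frac{d-1}{2}}\lesssim MV(q,d+1)\lesssim q^{\frac{d+1}{2}}.$$
See \cite{YGK12} for the lower bound and \cite{DGY11} for the upper bound. The upper exponent is attained by elliptic quadrics when $d=3$, and by Pohoata's examples when $d=2$. We show that it is correct in every dimension.

\begin{corollary}
Let $d\ge2$ and $\epsilon>0$. For every prime $q$,
$$q^{\frac{d+1}{2}-\epsilon}\lesssim MV(q,d+1)\le q^{\frac{d+1}{2}}+q.$$
\end{corollary}

\begin{proof}
For the lower bound, apply Theorem \ref{primes} with $k=d-1$. Take $u_i=(1,p_i)$, and let $v_i$ be the coefficient vector of an equation of $V_i$.

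We recall the standard proof of the upper bound. Suppose that $N\ge2$. The $u_i$ are nonzero and pairwise non-proportional, and so are the $v_i$. Let $U$ and $V$ be the sets of their nonzero multiples, each of size $(q-1)N$. Then
$$\sum_{u\in U}\sum_{v\in V}e(u\cdot v/q)=(q-1)N(q-N).$$
By Cauchy--Schwarz and Plancherel, this sum has absolute value at most $q^{\frac{d+1}{2}}(q-1)N$. Hence $N-q\le q^{\frac{d+1}{2}}$.
\end{proof}

\section{Concluding remarks}\label{remarks}

For hyperplanes, the parabolic grid gives the correct exponent both over $\R$ and over prime fields. For flats of higher codimension we have only a lower bound. The proof of Lemma \ref{highlow} uses the fact that an incidence is described by one equation.

\begin{problem}
Is $N_{d,k}(\delta)=\delta^{-s_{d,k}+o(1)}$ for all $k$? The first open case is that of lines in $\R^3$, where $s_{3,1}=\frac83$.
\end{problem}

The upper bound in Theorem \ref{main} loses $\delta^{-\epsilon}$, while Theorem \ref{plane} loses only a logarithm.

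\begin{problem}
Is $N_{d,d-1}(\delta)\lesssim\delta^{-\frac{d+1}{2}}(\log\frac1\delta)^{C}$ for every $d$, with $C$ depending on $d$? Can the logarithm be removed in the plane?
\end{problem}

Finally, the proof of Theorem \ref{primes} needs a ring $\Oo$ of large rank and bounded complexity that maps onto $\F_q$. Our choice of $\Oo$ does not work for a modulus with many prime factors.

\begin{problem}
For fixed $d$, does the largest matching vector family in $(\Z/q\Z)^{d+1}$ have size $q^{\frac{d+1}{2}+o(1)}$ as $q\to\infty$ through all integers?
\end{problem}

\begin{thebibliography}{20}

\bibitem{CPZ25} A. Cohen, C. Pohoata and D. Zakharov, {\it Lower bounds for incidences}, Invent. Math. \textbf{240} (2025).

\bibitem{D73} P. Delsarte, {\it An algebraic approach to the association schemes of coding theory}, Philips Res. Rep. Suppl. \textbf{10} (1973).

\bibitem{DGY11} Z. Dvir, P. Gopalan and S. Yekhanin, {\it Matching vector codes}, SIAM J. Comput. \textbf{40} (2011), 1154--1178.

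\bibitem{Fal85} K. J. Falconer, {\it On the Hausdorff dimensions of distance sets}, Mathematika \textbf{32} (1985), 206--212.

\bibitem{GSW19} L. Guth, N. Solomon and H. Wang, {\it Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

\bibitem{HPVZ26} Z. Hunter, C. Pohoata, J. Verstra\"ete and S. Zhang, {\it Large point-line matchings and small Nikodym sets}, arXiv:2601.19879 (2026).

\bibitem{IS10} A. Iosevich and S. Senger, {\it Sharpness of Falconer's estimate in continuous and arithmetic settings, geometric incidence theorems and distribution of lattice points in convex domains}, arXiv:1006.1397 (2010).

\bibitem{LZ25} A. Logunov and D. Zakharov, {\it A fractal-like configuration of point-line pairs for the minimal distance problem}, preprint (2025).

\bibitem{MWZ25} D. Maldague, H. Wang and D. Zakharov, {\it Heilbronn's triangle problem in three dimensions}, preprint (2025).

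\bibitem{P26} C. Pohoata, {\it The sharp exponent for the minimal distance problem}, arXiv:2607.20422 (2026).

\bibitem{R72} K. F. Roth, {\it On a problem of Heilbronn, II}, Proc. London Math. Soc. (3) \textbf{25} (1972), 193--212.

\bibitem{V05} P. Valtr, {\it Strictly convex norms allowing many unit distances and related touching questions}, manuscript (2005).

\bibitem{YGK12} C. Yuan, Q. Guo and H. Kan, {\it A novel elementary construction of matching vectors}, Inform. Process. Lett. \textbf{112} (2012), 494--496.

\end{thebibliography}

\end{document}
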